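\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathfrak{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\mathbf{p}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We study the sharp interface limit of the vector Allen--Cahn system for potentials that vanish on two manifolds. The limit expected in this Keller--Rubinstein--Sternberg problem consists of an interface moving by mean curvature and a harmonic map flow on each side. The two traces are the end points of a minimal heteroclinic connection and obey a natural transmission law. We show that this law is false in general: it fails for a polynomial potential whose wells are round spheres and whose minimal connections form a smooth circle. For real analytic potentials we prove that failure is confined to a closed, nowhere dense set of boundary values, away from which well-prepared solutions converge to the classical solution of the full system. No symmetry is assumed, and the connections may be degenerate to any order in the directions that move their end points. The one condition placed on them is automatic when a well is a hypersurface. For $C^\infty$ potentials, failure can occur densely along an arc of boundary values.
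\end{abstract}

\title[On the transmission law for gradient systems]{On the transmission law for gradient systems with manifolds of wells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we ask to what extent heteroclinic connections govern the dynamics of a phase transition. Given a potential $W:\R^N\to[0,\infty)$ vanishing on two disjoint compact manifolds $M_-$ and $M_+$, we seek the limit as $\e\to0$ of solutions to
\begin{equation}\label{AC}
\partial_tu_\e=\Delta u_\e-\e^{-2}\nabla W(u_\e)\quad\text{on }\T^n\times(0,T),
\end{equation}
where $\T^n=(\R/2\pi\mathbb Z)^n$ and $n\ge2$. This is the Keller--Rubinstein--Sternberg problem. The formal expansions of \cite{RSK1,RSK2} predict that the domain splits into phases $\Omega_\pm(t)$, that the interface $\Gamma_t$ between them moves by mean curvature, and that $u_\e$ approaches a harmonic map flow in each phase. Across $\Gamma_t$ the solution should follow a \emph{minimal connection}, a curve from $M_-$ to $M_+$ minimizing
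\[
H(U):=\int_{-\infty}^{+\infty}\frac12|U'|^2+W(U).
\]
Such curves are shortest geodesics of a degenerate metric \cite{S,ZS}, and in general only certain pairs of points occur as their end points \cite{LPW}. Writing $\PP\subset M_-\times M_+$ for the set of these \emph{minimal pairs}, and $\nu$ for the normal pointing into $\Omega_+(t)$, one arrives at the system
\begin{subequations}\label{KRS}
\begin{align}
&\Gamma_t\text{ moves by mean curvature},\label{Ka}\\
&v_\pm\in M_\pm,\quad \partial_tv_\pm-\Delta v_\pm\perp T_{v_\pm}M_\pm&&\text{in }\Omega_\pm(t),\label{Kb}\\
&(v_-,v_+)\in\PP&&\text{on }\Gamma_t,\label{Kc}\\
&(\partial_\nu v_-,-\partial_\nu v_+)\perp T_{(v_-,v_+)}\PP&&\text{on }\Gamma_t.\label{Kd}
\end{align}
\end{subequations}
The \emph{transmission law} \eqref{Kd} is the natural boundary condition for the Dirichlet integral under the constraint \eqref{Kc}, cf.\ \cite{LPW,LW}.

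Convergence to \eqref{KRS} is known for radial solutions when the wells are concentric circles \cite{BS}, for concentric spheres \cite{DW}, for the isotropic--nematic transition \cite{FWZZ,LL}, and for the two components of the orthogonal group \cite{FLWZ,W1}. In each of these models a symmetry group of $W$ acts transitively on $\PP$. Without symmetry, Liu \cite{Liu} obtained \eqref{Ka}--\eqref{Kc}, but not \eqref{Kd}, for potentials that are truncated functions of the distance to the wells. The problem for general wells is recorded as open in \cite{W2}.

Here we show that \eqref{KRS} is \emph{not} the correct limit for general potentials. For an explicit polynomial on $\R^4$, whose wells are nondegenerate round spheres and whose minimal pairs form a circle, there are well-prepared solutions of \eqref{AC} that do not converge to the smooth solution of \eqref{KRS}, cf.\ Theorem~\ref{thm:poly}. We then locate where this can happen. If $W$ is real analytic, there is an open dense subset $\PP^*$ of $\PP$ such that convergence holds as long as the traces of the classical solution remain in $\PP^*$, cf.\ Theorem~\ref{thm:main}. This requires one condition on the connections, namely that they cannot be deformed to first order with both ends held fixed. The condition always holds if one well is a hypersurface. It allows $\PP$ to be singular, and it allows arbitrary degeneracy under deformations that move the ends. Finally, analyticity cannot be replaced by smoothness, cf.\ Theorem~\ref{thm:smooth}.

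Both the failure and the proof are suggested by the following heuristic. The transition layer acts on the traces like a penalty $\e^{-1}f$, where $f\ge0$ vanishes exactly on $\PP$. The law \eqref{Kd} asserts that the force $\e^{-1}\nabla f$ becomes normal to $\PP$. This need not be so, since a valley of $f$ may run into $\PP$ at an oblique angle. The tangential force is, however, controlled by the energy if tangent fields of $\PP$ extend to Lipschitz fields $Z$ with
\[
|Z\cdot\nabla f|\le Cf.
\]
For analytic $f$, the Lipschitz stratifications of Mostowski and Parusi\'nski \cite{M,P} supply such fields away from a thin set. We use them in place of the missing symmetry.

In \S2 we study the one-dimensional problem and construct these approximate symmetries, cf.\ Theorem~\ref{thm:sym}. In \S3 we prove convergence. There we use the modulated energy of Fischer, Laux and Simon \cite{FLS}, in the vectorial form of \cite{LL,Liu}, and a weak--strong uniqueness argument with a defect measure in the spirit of \cite{BDS}. The counterexamples are in \S4. They need only Lemma~\ref{lem:data} and the definitions.

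\section{Deformations of minimal connections}

\subsection{Geometric framework}

Let $W:\R^N\to[0,\infty)$ be smooth, with zero set $\Z$. Let $d(p,p')$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over Lipschitz curves from $p$ to $p'$. We assume:
\begin{itemize}
\item[(A1)] There is $R_0$ such that $W(p)>0$ and $p\cdot\nabla W(p)\ge0$ for $|p|\ge R_0$.
\item[(A2)] $\Z$ contains disjoint closed connected submanifolds $M_\pm$, and $\ker D^2W(p)=T_pM_\pm$ for $p\in M_\pm$.
\item[(A3)] $\sigma:=d(M_-,M_+)<d(M_-,p)+d(p,M_+)$ for all $p\in\Z\setminus(M_-\cup M_+)$.
\end{itemize}
Condition (A3) is the strict triangle inequality of \cite{ZS}, and is vacuous when there are only two wells. Throughout we put $R:=3R_0$. Bold letters denote pairs. For a function $w$ of $z\in\R$ we write $\mathbf w(z):=(w(-|z|),w(|z|))$, and an unexplained $\pm$ is the sign of $z$.

Set $\psi:=\min\{d(\cdot,M_-),\sigma\}$. It is locally Lipschitz, with $|\nabla\psi|\le\sqrt{2W}$. In small tubular neighborhoods $\mathcal N_\pm$ of $M_\pm$ we have
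\begin{equation}\label{near}
|\psi-\psi|_{M_\pm}|\le d(\cdot,M_\pm)\le C\dist(\cdot,M_\pm)^2\le CW,
\end{equation}
and the first inequality holds everywhere. We also fix a smooth, compactly supported matrix field $\Pi$ on $\R^N$ such that
\begin{equation}\label{Pi}
\Pi(p)\text{ is the orthogonal projection onto }T_pM_\pm\text{ for }p\in M_\pm,\qquad \Pi^{\mathsf T}\nabla W\equiv0.
\end{equation}
It is obtained by patching the coordinates of the Morse--Bott lemma \cite{BH}, in which $W$ is the squared norm of the normal variables.

\begin{defn}
Let $\A$ be the class of bounded $w\in H^1_{loc}(\R;\R^N)$ with $H(w)<\infty$ and $\dist(w(z),M_\pm)\to0$ as $z\to\pm\infty$. Let $\A_R$ consist of those with $|w|\le R$. A minimal connection is a map $U\in\A$ with $H(U)=\sigma$. We call $w\in\A$ $L$-centered if $\int_J(\mathbf 1_{z>0}-\psi(w)/\sigma)\,dz=0$ for some bounded interval $J\supset(-L,L)$.
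\end{defn}

Clearly $H\ge\sigma$ on $\A$. A curve parametrized so that $|\gamma'|^2=2W(\gamma)+\eta$ has action at most its $d$-length plus $o(1)$ as $\eta\to0$. Radial projection onto $\{|p|\le R\}$ does not increase the action. Hence $\inf_{\A_R}H=\sigma$, and any $p$ with $|p|\le R$ can be joined to $M_\pm$ within that ball with action arbitrarily close to $d(p,M_\pm)$.

\begin{lem}\label{lem:1d}
There are positive constants $\eta<1$, $a$, $L_0$, $C$ such that the following hold for $w\in\A_R$ with $\mathcal D:=H(w)-\sigma\le\eta$.
\begin{enumerate}
\item If $\psi(w(0))=\sigma/2$ and $1\le L\le z$, then
\begin{gather*}
\int_{\R\setminus(-L,L)}\frac12|w'|^2+W(w)\le C(e^{-8aL}+\mathcal D),\\
|w(\pm z)-w(\pm L)|\le C\big(e^{-2aL}+\sqrt{z\mathcal D}\big).
\end{gather*}
\item If $w$ is $L_0$-centered, then $\psi(w(z_0))=\sigma/2$ for some $|z_0|\le L_0$.
\item Every sequence in $\A_R$ with $\psi(w_j(0))=\sigma/2$ and $H(w_j)\to\sigma$ has a subsequence converging locally uniformly to a minimal connection.
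\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:1d}]
We begin with (3). A subsequence converges locally uniformly to some $U$ with $H(U)\le\sigma$. Splitting the action of $w_j$ at $z$ gives $d(M_-,U(z))+d(U(z),M_+)\le\sigma$. By (A3), $U$ stays away from the compact set $\Z\setminus(M_-\cup M_+)$. Since $W(U(z))\to0$ as $|z|\to\infty$, each end of $U$ approaches $M_-$ or $M_+$. The function $\psi\circ w_j$ runs from $0$ to $\sigma$ with total variation at most $H(w_j)$, so $\psi\circ U$ is nondecreasing. As $\psi(U(0))=\sigma/2$, it follows that $U\in\A$ and $H(U)=\sigma$.

No action is lost in this limit. So for large $K$ and $j$, the action of $w_j$ outside $[-K,K]$ is too small for $w_j$ to leave $\mathcal N_\pm$. Arguing by contradiction, we find $\eta$ and $K$ such that every $w$ as in (1) lies in $\mathcal N_\pm$ for $\pm z\ge K$.

Let $\varphi(z)$ be the action of $w$ on $(z,\infty)$, where $z\ge K$. Replacing this part of $w$ by a segment to $M_+$ gives $\varphi\le\mathcal D+CW(w)\le\mathcal D-C\varphi'$. This and the same argument at $-\infty$ prove the first estimate in (1). The second follows from the Cauchy--Schwarz inequality on dyadic intervals.

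For (2), choose $z_0$ with $\psi(w(z_0))=\sigma/2$. By \eqref{near}, $\int_\R|\mathbf 1_{z>z_0}-\psi(w)/\sigma|\le C_0$. The centering condition then gives $\min\{|z_0|,L_0\}\le C_0$, and we take $L_0=C_0+1$.
\end{proof}

In particular minimal connections exist. They solve $U''=\nabla W(U)$, and they satisfy $|U|\le R_0$ because $|U|^2$ is convex wherever $|U|>R_0$. They converge at the rate $e^{-2a|z|}$ to limits $U(\pm\infty)\in M_\pm$, and $\PP$ is the set of pairs of such limits. A \emph{Jacobi field} along $U$ is a solution of $\Phi''=D^2W(U)\Phi$. Our last assumption is:
\begin{itemize}
\item[(A4)] Along any minimal connection $U$, every Jacobi field that tends to zero at both ends is a multiple of $U'$.
\end{itemize}

We decrease $a$ so that $4a^2$ is below the positive eigenvalues of $A_\pm:=D^2W(U(\pm\infty))$, for all $U$. Suppose that $\Phi'\in L^2(\R)$ and $\Phi''-D^2W(U)\Phi=O(e^{-a|z|})$. Then $\Phi=O(|z|^{1/2})$ at infinity, so $\Phi''-A_\pm\Phi=O(e^{-a|z|})$. Diagonalizing $A_\pm$, we find
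\begin{equation}\label{asym}
\Phi(\pm\infty)\in T_{U(\pm\infty)}M_\pm,\qquad|\Phi-\Phi(\pm\infty)|+|\Phi'|+|\Phi''|=O(e^{-a|z|}).
\end{equation}

\begin{rem}\label{rem:hyp}
If $M_+$ or $M_-$ is a hypersurface, then \emph{(A4)} holds.
\end{rem}

Indeed, let $\Phi$ be a Jacobi field with $\Phi(+\infty)=0$ whose component in the range of $A_+$ vanishes at $z_1$. Solving $\Phi''-A_+\Phi=O(e^{-2az})|\Phi|$ on $[z_1,\infty)$ gives $\sup|\Phi|\le Ce^{-2az_1}\sup|\Phi|$ there, so $\Phi=0$ if $z_1$ is large. Thus the Jacobi fields vanishing at $+\infty$ form a space of dimension at most $\operatorname{codim}M_+$.

\subsection{Reduction to finite dimensions}

Let $C_a$ be the space of continuous maps $\R\to\R^N$ with norm $\sup e^{a|z|}|\cdot|$. Let $\mathcal X$ be the set of $C^2$ maps $U$ with limits in $M_\pm$ for which $U-U(\pm\infty)$, $U'$ and $U''$ are $O(e^{-a|z|})$. It is the product of $M_-\times M_+$ with a Banach space. We also use
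\[
\|\phi\|_*^2:=\int_\R|\phi'|^2+\int_{-1}^1|\phi|^2,\qquad\text{so that}\quad|\phi(z)|^2\le C(1+|z|)\|\phi\|_*^2.
\]
The next result is an analytic Lyapunov--Schmidt reduction, as in \cite{Si}, adapted to free ends.

\begin{prop}\label{prop:LS}
Let $W$ be real analytic and satisfy \emph{(A1)--(A4)}, and let $U_0$ be a minimal connection. There are $\varrho_0,\dots,\varrho_k\in C_c^\infty((-1,1);\R^N)$, a closed ball $\mathcal B\subset\R^k$ about $0$, and a family $U_q\in\mathcal X$ extending $U_0$ and analytic near $\mathcal B$, with the following properties.
\begin{enumerate}
\item $-U_q''+\nabla W(U_q)$ lies in the span of the $\varrho_i$. The map $\p(q):=(U_q(-\infty),U_q(+\infty))$ is an analytic embedding, and $f(q):=H(U_q)-\sigma\ge0$ is analytic.
\item There are a bounded interval $I_0$, a neighborhood $\mathcal O$ of $U_0$ in $L^2(I_0)$, and Lipschitz maps $\tau:\mathcal O\to[-1,1]$ and $q:\mathcal O\to\mathcal B$ such that, for $w\in\A_R\cap\mathcal O$ with $H(w)\le\sigma+1$, the difference $\phi:=w-U_q(\cdot-\tau)$ satisfies
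\begin{equation}\label{coer}
\int\varrho_i(\cdot-\tau)\cdot\phi=0\quad(0\le i\le k),\qquad H(w)-\sigma\ge f(q)+c\|\phi\|_*^2.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:LS}]
Let $\Phi_0=U_0',\Phi_1,\dots,\Phi_k$ be a basis of the Jacobi fields with derivative in $L^2$. Choose the $\varrho_i$ so that $\int\varrho_i\cdot\Phi_j=\delta_{ij}$.

\smallskip
{\bf Step 1.} We claim that there is $c>0$ such that, for all large $L$ and all $\phi$ orthogonal to the $\varrho_i$ with $\|\phi\|_*<\infty$,
\begin{equation}\label{QL}
\mathcal Q_L(\phi):=\int_\R|\phi'|^2+\int_{-L}^LD^2W(U_0)\phi\cdot\phi\ge c\|\phi\|_*^2.
\end{equation}
Otherwise there are $L_j\to\infty$ and such $\phi_j$ with $\|\phi_j\|_*=1$ and $\limsup\mathcal Q_{L_j}(\phi_j)\le0$. We may assume $\phi_j\to\phi$ locally uniformly. Since $D^2W(U_0)\ge-Ce^{-a|z|}$, Fatou's lemma gives
\[
\limsup_j\int|\phi_j'|^2+\int D^2W(U_0)\phi\cdot\phi\le0.
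\]
Hence $\phi\ne0$ and $\mathcal Q_\infty(\phi)\le0$. By minimality, $\mathcal Q_\infty\ge0$ on maps with compact support. Cutting off extends this to all maps with $\|\cdot\|_*<\infty$, since these are $o(|z|^{1/2})$. So $\phi$ minimizes $\mathcal Q_\infty$ and is a Jacobi field. Being orthogonal to the $\varrho_i$, it vanishes, a contradiction.

\smallskip
{\bf Step 2.} By (A2) and the implicit function theorem, $M_\pm$ are analytic. The map
\[
(U,\ell)\mapsto\Big(-U''+\nabla W(U)-\sum\ell_i\varrho_i,\ \Big(\int\varrho_i\cdot(U-U_0)\Big)_i\Big)
\]
from $\mathcal X\times\R^{k+1}$ to $C_a\times\R^{k+1}$ is analytic. To see this, complexify $W$ and local parametrizations of $M_\pm$, along which $\nabla W$ still vanishes.

Its differential at $(U_0,0)$ is injective. Indeed, pairing the linearized equation with the $\Phi_j$ gives $\ell=0$, and then the constraints give $\Phi=0$. For surjectivity, the $\Phi_j$ account for the second component. By \eqref{QL}, $\mathcal Q_\infty$ is bounded and coercive on the space of maps orthogonal to the $\varrho_i$ with squared norm $\|\phi\|_*^2+\int A_\pm\phi\cdot\phi$. The Lax--Milgram lemma therefore solves the linearized equation for any right side in $C_a$, and by \eqref{asym} the solution is tangent to $\mathcal X$.

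We define $(U_q,\ell(q))$ as the preimage of $(0,(0,q))$ near $(U_0,0)$. Then $\partial_{q_i}f=\ell_i$, so $f$ is analytic. At $q=0$ we have $\partial_{q_i}U_q=\Phi_i$, so (A4) says that $D\p(0)$ is injective. This proves (1).

\smallskip
{\bf Step 3.} Let $I_0=(-L-2,L+2)$, with $L$ to be chosen. Since $\int\varrho_0\cdot U_0'=1$, the equation $\int\varrho_0\cdot(w(\cdot+\tau)-U_0)=0$ defines a smooth function $\tau(w)$ near $U_0$ in $L^2(I_0)$. Put $q_i(w):=\int\varrho_i\cdot(w(\cdot+\tau)-U_0)$. This gives the orthogonality in \eqref{coer}. After a translation we may take $\tau=0$, and then
\[
H(w)-H(U_q)=\int\frac12|\phi'|^2+\mathcal T(U_q,\phi),\qquad\mathcal T(p,\phi):=W(p+\phi)-W(p)-\nabla W(p)\cdot\phi.
\]
We have $\mathcal T(p,\phi)\ge0$ for $p\in M_\pm$, and $|\mathcal T(p,\phi)-\mathcal T(p',\phi)|\le C|p-p'||\phi|^2$ on bounded sets. Hence $\mathcal T(U_q,\phi)\ge-Ce^{-a|z|}|\phi|^2$, and we fix $L$ so large that the region $|z|>L$ contributes at least $-\frac c8\|\phi\|_*^2$. If $\mathcal O$ is small, then $w$ and $U_q$ are uniformly close to $U_0$ on $(-L,L)$, since $H(w)\le\sigma+1$. Taylor's formula and \eqref{QL} now give \eqref{coer}.
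\end{proof}

\subsection{Existence of approximate symmetries}

In this subsection $W$ is real analytic and satisfies (A1)--(A4). Let $\mathcal U$ be the set of minimal connections with $\psi(U(z_0))=\sigma/2$ for some $|z_0|\le L_0$. It is compact by Lemma~\ref{lem:1d}. We cover it by finitely many neighborhoods $\mathcal O_j$ from Proposition~\ref{prop:LS}, regarded as subsets of one space $L^2(I)$, and write $\mathcal B_j,\p_j,f_j$ for the associated data. By \eqref{coer},
\[
\PP=\bigcup_j\p_j\big(\{q\in\mathcal B_j:f_j(q)=0\}\big),
\]
so $\PP$ is compact and subanalytic.

We use the following theorem of Parusi\'nski \cite[\S1]{P}. Let $X\subset\R^m$ be compact and subanalytic, and let finitely many compact subanalytic subsets be given. Then there is a filtration $X=X^m\supset\dots\supset X^0\supset X^{-1}=\emptyset$ by closed subanalytic sets such that:
\begin{itemize}
\item each $X^i\setminus X^{i-1}$ is empty or an $i$-dimensional analytic manifold, whose components are called strata;
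\item each of the given subsets is a union of strata;
\item every Lipschitz vector field on $X^i$ that is tangent to the strata extends to a Lipschitz vector field on $X$ that is tangent to the strata.
\end{itemize}
The idea of applying such a theorem to a graph together with the zero section comes from the study of Lipschitz contact equivalence, cf.\ \cite{RV}.

\begin{lem}\label{lem:strat}
There is a subanalytic manifold $\PP^*$, open and dense in $\PP$, with the following property. Every smooth tangent field on $\PP^*$ with compact support, extended by zero to $\PP$, is the restriction of a compactly supported Lipschitz map $Z=(Z_-,Z_+):\R^{2N}\to\R^{2N}$ such that, on each $\mathcal B_j$,
\begin{equation}\label{log}
Z(\p_j(q))=D\p_j(q)Y_j(q)\quad\text{with }Y_j\text{ Lipschitz and}\quad|Y_j\cdot\nabla f_j|\le Cf_j.
\end{equation}
\end{lem}

The components of $\PP^*$ may have different dimensions.

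\begin{proof}[Proof of Lemma~\ref{lem:strat}]
Identify $\R^{2N}$ with $\R^{2N}\times\{0\}\subset\R^{2N+1}$. Stratify a large closed ball $X\subset\R^{2N+1}$ compatibly with $X\cap\R^{2N}$, with $\PP$, with the sets $\p_j(\mathcal B_j)$, and with the graphs $\{(\p_j(q),f_j(q)):q\in\mathcal B_j\}$. Let $\PP^*$ be the set of points near which $\PP$ coincides with a single stratum. It is open and subanalytic. It is dense because, in any open subset of $\PP$, it contains the points of the strata of largest dimension.

It suffices to treat a field supported in one stratum, of dimension $i$. Its extension by zero to $X^i$ is Lipschitz. Extend it to $X$, and let $Z$ be the restriction to $X\cap\R^{2N}$. By tangency, the extended field has the form $(D\p_jY_j,0)$ at $(\p_j(q),0)$, and the form $(D\p_j\tilde Y,\nabla f_j\cdot\tilde Y)$ at $(\p_j(q),f_j(q))$. These two points are at distance $f_j(q)$. Hence $|Y_j-\tilde Y|+|\nabla f_j\cdot\tilde Y|\le Cf_j$, which gives \eqref{log}. Finally, multiply $Z$ by a smooth cutoff that equals one on the original support and is supported close to it.
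\end{proof}

We now lift $Z$ to a deformation of arbitrary profiles. Fix a smooth even function $\vartheta$ with values in $[0,1]$ that vanishes near $0$ and equals one for $|z|\ge1$.

\begin{thm}\label{thm:sym}
For $Z$ as in Lemma~\ref{lem:strat} there is an operator
\[
\Y[w](z)=\mathcal H(z,\mathbf w(z),w|_I),\qquad\mathcal H:\R\times\R^{2N}\times L^2(I)\to\R^N,
\]
with the following properties.
\begin{enumerate}
\item $\mathcal H(z,\mathbf b,w)$ is uniformly Lipschitz in $\mathbf b$. Its local Lipschitz constants in $z$ and in $w$ are at most $Ce^{-a|z|}$, and
\[
|\mathcal H(z,\mathbf b,w)-\vartheta(z)\Pi(b_\pm)Z_\pm(\mathbf b)|\le Ce^{-a|z|}.
\]
\item For $w\in\A_R$ put $G_w:=w'\cdot\Y[w]'+\nabla W(w)\cdot\Y[w]$. Then $\int|G_w|\le CH(w)$. If moreover $w$ is $L$-centered with $L\ge L_0$, and $\chi:\R\to[0,1]$ is continuous and equals one on $(-L,L)$, then
\begin{equation}\label{key}
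\Big|\int\chi\,G_w\Big|\le C\big(H(w)-\sigma+e^{-aL}\big).
\end{equation}
\end{enumerate}
\end{thm}

The point of \eqref{key} is that the first variation of $H$ along $\Y$ is bounded by the excess $H(w)-\sigma$, and not merely by its square root.

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
For $w\in\mathcal O_j$ take $\tau$ and $q$ from Proposition~\ref{prop:LS}, and put
\[
U:=U_q(\cdot-\tau),\quad\p:=\p_j(q),\quad\Phi:=\big(D_qU_q\,Y_j(q)\big)(\cdot-\tau),\quad\beta:=\Phi-\vartheta\,\Pi(U)Z_\pm(\p).
\]
By \eqref{log} we have $\Phi(\pm\infty)=Z_\pm(\p)\in T_{p_\pm}M_\pm$. Hence $\beta$, $\beta'$ and $\mathbf U-\p$ are $O(e^{-a|z|})$, as are the Lipschitz constants of $\beta(z)$ and $\mathbf U(z)-\p$ with respect to $(\tau,q)$. Define
\[
\mathcal H_j:=\beta(z)+\vartheta(z)\Pi(b_\pm)Z_\pm\big(\mathbf b-\mathbf U(z)+\p\big),\qquad\mathcal H_0:=\vartheta(z)\Pi(b_\pm)Z_\pm(\mathbf b).
\]
Choose Lipschitz functions $\rho_j\ge0$ on $L^2(I)$, supported in $\mathcal O_j$, whose sum is at most one and equals one near $\mathcal U$. Then $\mathcal H:=\mathcal H_0+\sum\rho_j(w)(\mathcal H_j-\mathcal H_0)$ satisfies (1).

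From (1) and \eqref{Pi} we get $|G_w|\le C(|\mathbf w'|^2+e^{-a|z|})$. This proves the first bound in (2), and also \eqref{key} when $H(w)-\sigma$ exceeds any fixed positive number. In the remaining case, Lemma~\ref{lem:1d} shows that $\sum\rho_j(w)=1$ and that $\int_{|z|>L}|G_w|$ is bounded by the right side of \eqref{key}. It therefore suffices to show that $|\int G_w|\le C(H(w)-\sigma)$ when $\mathcal H$ is replaced by a single $\mathcal H_j$ with $w\in\mathcal O_j$.

Write $\phi=w-U$, $Z^0=Z_\pm(\p)$ and $Z^1=Z_\pm(\p+\bphi)$. Then
\[
\Y=\beta+\vartheta\,\Pi(w)Z^1=\Phi+\Xi,\qquad\Xi:=\vartheta\big(\Pi(w)Z^1-\Pi(U)Z^0\big).
\]
Since $Z^0$ is constant on each half-line,
\[
|\Xi|\le C|\bphi|,\qquad|\Xi'|\le C\big(|\bphi'|+e^{-a|z|}|\bphi|\big).
\]
Both $E:=-U''+\nabla W(U)$ and $-\Phi''+D^2W(U)\Phi$ lie in the span of the $\varrho_i(\cdot-\tau)$, so the latter is orthogonal to $\phi$. Integration by parts gives
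\[
\int G_w=\int E\cdot\Phi+\int E\cdot\Xi+\int\phi'\cdot\Xi'+\int\Theta,
\]
where $\Theta:=(\nabla W(w)-\nabla W(U))\cdot\Y-D^2W(U)\Phi\cdot\phi$.

The first term is $Y_j\cdot\nabla f_j=O(f_j)$. The inequality $H(U-tE)\ge\sigma$, for a small fixed $t>0$, gives $\|E\|_{L^2}^2\le Cf_j$. So the second term is $O(f_j+\|\phi\|_*^2)$. The third is $O(\|\phi\|_*^2)$. For the fourth, we use the identity $\Pi^{\mathsf T}\nabla W=0$ at $w$ and at $U$, and its derivative at $U$, to write
\begin{align*}
\Theta={}&\big(\nabla W(w)-\nabla W(U)-D^2W(U)\phi\big)\cdot\beta\\
&-\vartheta\,\nabla W(U)\cdot\Big(\big(\Pi(w)-\Pi(U)-D\Pi(U)[\phi]\big)Z^1+D\Pi(U)[\phi](Z^1-Z^0)\Big).
\end{align*}
Thus $|\Theta|\le Ce^{-a|z|}|\bphi|^2$. Altogether $|\int G_w|\le C(f_j+\|\phi\|_*^2)$, and \eqref{coer} completes the proof.
\end{proof}

\section{Convergence to the sharp interface system}

\subsection{Convergence away from an exceptional set}

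Let $\Gamma_t$, $0\le t\le T$, be a smooth mean curvature flow of closed embedded hypersurfaces separating $\T^n$ into open sets $\Omega_\pm(t)$. Let $s(x,t)$ be the signed distance, positive in $\Omega_+(t)$, and fix $\delta_0$ so that $s$ is smooth where $|s|\le2\delta_0$. There we use coordinates $x=y+s\nu(y)$ with $y\in\Gamma_t$. For a map $u$ we write $\mathbf u(y,s):=(u(y,-|s|),u(y,|s|))$, which on $\Gamma_t$ is the pair of traces. An unexplained $\pm$ is now the sign of $s$.

Fix a smooth even $\zeta:\R\to[0,1]$, supported in $(-\delta_0,\delta_0)$, with $\zeta(s)=1-s^2$ near $0$ and $\zeta(s)<1$ for $s\ne0$. Following \cite{FLS}, put $\xi:=\zeta(s)\nabla s$ and
\[
e_\e:=\frac12|\nabla u_\e|^2+\e^{-2}W(u_\e),\qquad\Psi_\e:=\e^{-1}\psi(u_\e),\qquad\mu_\e:=e_\e-\xi\cdot\nabla\Psi_\e.
\]
Since $|\nabla\Psi_\e|\le e_\e$, we have $\mu_\e\ge0$. This density measures the energy left after the cost of the interface is removed.

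\begin{defn}
A classical solution is a solution $v=v_\pm$ of \eqref{KRS} that is smooth up to the interface from each side for $0\le t\le T$, and such that $\PP$ is a smooth manifold near every value of $\mathbf v$ on the interface. We say that $u_\e$ is well prepared for $v$ at time $t$ if $u_\e(t)\in H^1$, $|u_\e(t)|\le R$, $u_\e(t)\to v(t)$ in $L^2$, and
\[
\limsup_{\e\to0}\int_{\T^n}\mu_\e(t)\le\frac12\int_{\T^n\setminus\Gamma_t}|\nabla v(t)|^2.
\]
\end{defn}

\begin{thm}\label{thm:main}
Let $W$ be real analytic and satisfy \emph{(A1)--(A4)}. Let $v$ be a classical solution whose traces lie in the open dense subset $\PP^*$ of $\PP$ given by Lemma~\ref{lem:strat}. If the solutions $u_\e$ of \eqref{AC} are well prepared for $v$ at $t=0$, then
\[
u_\e\to v\quad\text{in }C([0,T];L^2(\T^n)).
\]
Moreover, at every $t\in[0,T]$ they are well prepared for $v$, and $u_\e(t)\to v(t)$ in $H^1_{loc}(\T^n\setminus\Gamma_t)$.
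\end{thm}

By Remark~\ref{rem:hyp} we obtain a statement with no hypothesis on the connections.

\begin{cor}
Theorem~\ref{thm:main} holds for every real analytic potential satisfying \emph{(A1)--(A3)} such that $M_-$ or $M_+$ is a hypersurface. This includes potentials vanishing on two closed curves in the plane.
\end{cor}

As in \cite{FLWZ,DW}, the existence of a classical solution is a hypothesis; see \cite{LW,W2} for results on it. Those convergence theorems require data close to a high order expansion, whereas here only the energy is prepared. The usual gluing produces such data.

\begin{lem}\label{lem:data}
Assume \emph{(A1)--(A3)}. Let $y\mapsto U_y\in\mathcal X$ be a smooth family of minimal connections with end points $\mathbf v(y,0)$, $y\in\Gamma_0$. Let $\chi_0$ be a smooth even cutoff supported in $(-\delta_0,\delta_0)$ and equal to one near $0$. Then
\[
u_\e(\cdot,0):=v(\cdot,0)+\chi_0(s)\big(U_y(s/\e)-U_y(\pm\infty)\big)
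\]
is well prepared for $v$ at $t=0$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:data}]
Let $L=3a^{-1}|\log\e|$. For $|s|\ge\e L$ we have $u_\e-v=O(\e^2)$ in $C^1$, so $\mu_\e=\frac12|\nabla v|^2+o(1)$. For $|z|\le L$ the profile $w(z)=u_\e(y,\e z)$ differs from $U_y$ by $O(\e L)$ in $W^{1,\infty}$. Since $U_y$ is a critical point, the action of $w$ on $(-L,L)$ is at most $\sigma+C\e^2L^3$. Also $\psi(w(L))-\psi(w(-L))\ge\sigma-C\e^2$ by \eqref{near}. Hence the nonnegative function $\frac12|\partial_su_\e|^2+\e^{-2}W(u_\e)-\partial_s\Psi_\e$ has integral $O(\e L^3)$ over $\{|s|<\e L\}$. On this set it differs from $\mu_\e$ by $O(L^2)$.
\end{proof}

For the rest of \S3 we assume the hypotheses of Theorem~\ref{thm:main}. Constants $C$ do not depend on $\e$, on $t$, or on the small parameter $\delta\in(0,\delta_0/3)$ used below. We let $\e\to0$ first, passing to subsequences freely, and then $\delta\to0$. We fix an even cutoff $\chi=\chi(s)$ with values in $[0,1]$, equal to one for $|s|\le\delta/2$ and supported in $|s|<\delta$, with $|\chi'|\le C/\delta$.

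\subsection{Energy estimates and compactness}

Put $V:=-\partial_ts$, and let $B$ be a smooth vector field equal to $V\nabla s$ for $|s|\le\delta_0$. A dot denotes the derivative $\partial_t+B\cdot\nabla$. In this strip $\dot s=0$ and $\partial_sV=0$, while \eqref{Ka} means that $V+\Delta s=O(s)$. Consequently
\begin{equation}\label{geom}
\xi_i\partial_iB=0,\qquad\xi_k\nabla B_k=-\dot\xi,\qquad\kappa^2\le C(1-\zeta^2)\quad\text{for }\kappa:=\dv\xi+B\cdot\xi.
\end{equation}

By (A1) and the maximum principle, $|u_\e|\le R$. Mollifying $\psi$ and taking a weak-$*$ limit, we find $g=g_\e(x,t)\in\R^N$ with $|g|^2\le2W(u_\e)$ and $\nabla_{x,t}\psi(u_\e)=g\cdot\nabla_{x,t}u_\e$. With $Q_i:=\partial_iu_\e-\e^{-1}\xi_ig$ we have
\begin{equation}\label{mu1}
\mu_\e\ge\frac12|Q|^2+(1-\zeta^2)\e^{-2}W(u_\e),\qquad\mu_\e\ge(1-\zeta)e_\e.
\end{equation}
Let $\nabla^\top$ be the gradient along level sets of $s$. From $|\partial_s\Psi_\e|\le\frac12|\partial_su_\e|^2+\e^{-2}W(u_\e)$ we also get, at each time and for $|s|\le\delta_0$,
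\begin{equation}\label{mu2}
|\nabla^\top u_\e|^2\le2\mu_\e,\qquad0\le e_\e-\partial_s\Psi_\e\le2\mu_\e,\qquad s^2e_\e\le C\mu_\e.
\end{equation}

Multiply \eqref{AC} by $\dot u_\e$, and differentiate $\int\xi\cdot\nabla\Psi_\e$ in time. This gives $\frac{d}{dt}\int\mu_\e=\int\mathcal R_\e$, where by \eqref{geom} the integrand has the two forms
\begin{align}
\mathcal R_\e&=-\partial_tu_\e\cdot\dot u_\e+e_\e\dv B-\partial_iB_k\,\partial_iu_\e\cdot\partial_ku_\e+\dot\Psi_\e\dv\xi-(\dot\xi+\xi\dv B)\cdot\nabla\Psi_\e\label{R1}\\
&=-|\dot u_\e|^2+\dot u_\e\cdot(B_iQ_i+\e^{-1}\kappa g)+\mu_\e\dv B-\partial_iB_k\,Q_i\cdot Q_k.\notag
\end{align}
The second form and \eqref{mu1} yield $\mathcal R_\e\le-\frac12|\dot u_\e|^2+C\mu_\e$. By Gronwall's inequality,
\begin{equation}\label{apriori}
\sup_t\int\mu_\e+\int_0^T\!\!\int|\dot u_\e|^2\le C.
\end{equation}

Thus $\int_{\{|s|>\delta\}}e_\e\le C_\delta$ at every time. After pulling back by the flow of $B$, the Arzel\`a--Ascoli theorem gives a limit $u_\e\to u$ in $C([0,T];L^2)$ and almost everywhere. It satisfies $u\in\Z$ and $\dot u\in L^2$, and it is locally $H^1$ in space-time away from the interface. The sets $M_\pm$ are open and closed in $\Z$, and $u(0)=v(0)$. Therefore $u\in M_\pm$ in $\Omega_\pm(t)$.

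Next we claim that
\begin{equation}\label{dsmall}
\sup_t\ \e^{-1}\int_{\{\pm s>\delta\}}d(u_\e,M_\pm)\to0\quad\text{as }\e\to0.
\end{equation}
The gradient of $\e^{-1}d(u_\e,M_\pm)$ is at most $e_\e$, so it is bounded in $L^1(\{\pm s>\delta\})$. By \eqref{near}, the function itself is at most $C\e e_\e$ where $u_\e\in\mathcal N_\pm$. So it tends to zero in measure, uniformly in $t$. The Sobolev--Poincar\'e inequality bounds it in $L^{n/(n-1)}$, and \eqref{dsmall} follows.

In particular $\nabla_{x,t}\Psi_\e\to0$ as a distribution away from the interface, so $\mu_\e$ and $e_\e$ have the same limit there. The same holds at each fixed time. Writing $\nabla u$ for the gradient off $\Gamma_t$, we obtain $\int|\nabla u(t)|^2\le C$. Hence $\partial_tu:=\dot u-B\cdot\nabla u$ lies in $L^2$. Furthermore,
\[
\mu_\e\,dx\,dt\rightharpoonup\frac12|\nabla u|^2dx\,dt+\lambda
\]
for a measure $\lambda\ge0$. Away from the interface, $\lambda$ is the limit of $\frac12|\nabla u_\e-\nabla u|^2+\e^{-2}W(u_\e)$. By \eqref{apriori}, its time marginal has a bounded density, which we call $D(t)$.

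We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\T^n)$. Integrating over $\T^n\setminus\Gamma_t$, we set
\[
\fa(\phi,\varphi):=\int\partial_i\phi\cdot\partial_i\varphi,\qquad\fb(\phi,\varphi):=\int(\delta_{ik}\dv B-\partial_iB_k-\partial_kB_i)\,\partial_i\phi\cdot\partial_k\varphi.
\]
For piecewise smooth maps, $\frac{d}{dt}\fa(\phi,\varphi)=\fa(\dot\phi,\varphi)+\fa(\phi,\dot\varphi)+\fb(\phi,\varphi)$.

\begin{lem}\label{lem:energy}
For every $t_1\in[0,T]$,
\begin{equation}\label{EI}
\limsup_{\e\to0}\int\mu_\e(t_1)\le\frac12\fa(v,v)\Big|_{t=0}+\int_0^{t_1}\Big(-\langle\partial_tu,\dot u\rangle+\frac12\fb(u,u)+CD\Big)dt.
\end{equation}
For almost every $t_1$, the left side is at least $\frac12\fa(u,u)+D$ evaluated at $t_1$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Since $\mathcal R_\e\le C\mu_\e$, the integral of $\chi\mathcal R_\e$ is in the limit at most $C\int_0^{t_1}D+o_\delta(1)$. For $(1-\chi)\mathcal R_\e$ we use \eqref{R1}. The terms containing $\Psi_\e$ tend to zero by \eqref{dsmall}, after an integration by parts. Write
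\[
-\partial_tu_\e\cdot\dot u_\e=-\big|\partial_tu_\e+\tfrac12B\cdot\nabla u_\e\big|^2+\tfrac14|B\cdot\nabla u_\e|^2.
\]
The integral of the first term is weakly upper semicontinuous. All remaining terms are quadratic in $\nabla u_\e$ or multiples of $\e^{-2}W(u_\e)$, so they pass to the limit with an error of at most $C\int_0^{t_1}D$. Letting $\delta\to0$ gives \eqref{EI}. The last assertion holds because $\frac12\fa(u,u)+D$ is the weak-$*$ limit of the bounded functions $t\mapsto\int\mu_\e(t)$.
\end{proof}

\subsection{The flux through the transition layer}

For $y\in\Gamma_t$ define
\[
m(y):=\e+\int_{-3\delta}^{3\delta}\mu_\e\,ds+\frac1{\e\delta}\int_{2\delta<|s|<3\delta}d(u_\e,M_\pm)\,ds.
\]
By \eqref{apriori} and \eqref{dsmall}, $\int_{\Gamma_t}m\le C$ for small $\e$, and
\begin{equation}\label{mlim}
\limsup_{\e\to0}\int_0^{t_1}\!\!\int_{\Gamma_t}m\le C\int_0^{t_1}D+o_\delta(1).
\end{equation}
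From \eqref{mu2} and $0\le\psi\le\sigma$ we have
\begin{equation}\label{slice}
\e\int_{-3\delta}^{3\delta}e_\e\,ds\le\sigma+2\e m.
\end{equation}
On each normal line there are points with $\pm s\in(2\delta,3\delta)$ at which $d(u_\e,M_\pm)\le\e m$. Cut the line there and attach nearly optimal paths to $M_\pm$. For any $s_0\in(-2\delta,2\delta)$ this produces $w\in\A_R$ with
\begin{equation}\label{ext}
w(z)=u_\e(y,s_0+\e z)\quad\text{for }|s_0+\e z|\le2\delta,\qquad H(w)\le\sigma+C\e m(y).
\end{equation}

\begin{lem}\label{lem:pair}
For almost every $t$ we have $\mathbf u\in\PP$ almost everywhere on $\Gamma_t$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
By Fatou's lemma, for almost every $(y,t)$ there is a subsequence along which $m(y)$ is bounded and $u_\e(y,s)\to u(y,s)$ for almost every $s$. We can then choose $s_0=s_0(\e)\to0$ with $\psi(u_\e(y,s_0))=\sigma/2$. The profiles \eqref{ext} have excess $O(\e)$, so by Lemma~\ref{lem:1d} they subconverge to a minimal connection $U$. The second estimate in Lemma~\ref{lem:1d}(1) gives
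\[
|u(y,\pm s)-U(\pm L)|\le Ce^{-2aL}+C_{y,t}\sqrt s\quad\text{for almost every }s\in(0,\delta).
\]
Now let $s\to0$ and $L\to\infty$.
\end{proof}

\begin{lem}\label{lem:flux}
Let $Z$ be as in Lemma~\ref{lem:strat}, and let $\alpha(y,t)$ be a smooth scalar function. As $\e\to0$, uniformly in $t\in(0,T]$,
\[
\Big|\int_{\Gamma_t}\!\int\alpha\,\chi'\,\partial_su_\e\cdot\Pi(u_\e)Z_\pm(\mathbf u_\e)\,ds\,dy\Big|\le C\int_{\Gamma_t}m+C\sqrt\delta\,\big(1+\|\dot u_\e\|\big)+o(1).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
{\bf Step 1.} We first locate the layer by a Lipschitz graph. Put
\[
h(y):=\int_{-2\delta}^{2\delta}\big(\mathbf 1_{s>0}-\psi(u_\e)/\sigma\big)\,ds.
\]
By \eqref{mu2} and \eqref{slice},
\[
|\nabla h|^2\le C\int W(u_\e)\,ds\int|\nabla^\top u_\e|^2ds\le C\e m(1+\e m).
\]
We use Lipschitz truncation, cf.\ \cite{AF}. Let $\mathcal M$ be the maximal operator on $\Gamma_t$, and let $\Sigma:=\{\mathcal M(\e m)>1\}$. Then $|\Sigma|\le C\e\int m$. Off $\Sigma$ we have $\mathcal M|\nabla h|\le C$, so $h$ is $C$-Lipschitz there. Extend it to a $C$-Lipschitz function $\bar h$ on $\Gamma_t$ with $|\bar h|\le2\delta$. Since $\e m\le1$ almost everywhere off $\Sigma$,
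\begin{equation}\label{hbar}
|\Sigma|+\int_{\Gamma_t}|\nabla\bar h|^2\le C\e\int_{\Gamma_t}m.
\end{equation}
The convergence of $u_\e$ in $C([0,T];L^2)$ shows that $h$, and hence $\bar h$, tends to zero in $L^1$ uniformly in $t$. By the Lipschitz bound $\sup|\bar h|\to0$, and we may assume $|\bar h|\le\delta/4$.

Let $w_y$ be the profile \eqref{ext} with $s_0=\bar h(y)$, and let $L:=\delta/(4\e)$. For $y\notin\Sigma$, the definition of $h$ says that $w_y$ is $L$-centered.

\smallskip
{\bf Step 2.} With $\Y$ from Theorem~\ref{thm:sym}, define
\[
\varphi(y,s):=\alpha(y,t)\chi(s)\,\Y[w_y]\big((s-\bar h(y))/\e\big).
\]
This involves only the values of $u_\e$ at $(y,s)$, at $(y,2\bar h-s)$, and on the window $s\in\bar h+\e I$. So it does not depend on the attached paths. It is Lipschitz, and $|\varphi|\le C$. By Theorem~\ref{thm:sym}(1), \eqref{mu2}, \eqref{slice} and $|\nabla\bar h|\le C$,
\begin{align}
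\int|\nabla_y\varphi|^2ds&\le C\delta+C\int_{-2\delta}^{2\delta}\big(|\nabla^\top u_\e|^2+|\nabla\bar h|^2|\partial_su_\e|^2\big)ds+\frac C\e|\nabla\bar h|^2\notag\\
&\le C\big(\delta+m+\e^{-1}|\nabla\bar h|^2\big).\label{tang}
\end{align}
Here the dependence on the window costs nothing more. Its $L^2(I)$ norm, squared, carries a factor $\e^{-1}$, which is cancelled by $\int e^{-2a|s-\bar h|/\e}ds\le C\e$.

In the strip, \eqref{AC} reads
\[
\partial_s^2u_\e-\e^{-2}\nabla W(u_\e)=\dot u_\e-(V+\Delta s)\partial_su_\e-\Delta^\top u_\e,
\]
where $\Delta^\top$ is the Laplacian on level sets of $s$. Multiply by $\varphi$ and integrate with respect to $ds\,dy$. The first term on the right contributes at most $C\sqrt\delta\|\dot u_\e\|$. The second contributes at most $C\int(\delta+m)$, by \eqref{mu2}. After an integration by parts on the level sets, the third has the same bound, by \eqref{tang} and \eqref{hbar}. The left side equals
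\[
-\int_{\Gamma_t}\alpha\Big(\int\chi'\,\partial_su_\e\cdot\Y[w_y]\,ds+\frac1\e\int\chi(\bar h+\e z)\,G_{w_y}\,dz\Big)dy.
\]
By Theorem~\ref{thm:sym}(2) and \eqref{ext}, the second term in parentheses is $O(m+\e^{-1}e^{-aL})$ off $\Sigma$ and $O(m+\e^{-1})$ on $\Sigma$. By \eqref{hbar}, its integral is at most $C\int m+o(1)$.

Finally, on the support of $\chi'$, Theorem~\ref{thm:sym}(1) gives
\[
|\Y[w_y]-\Pi(u_\e)Z_\pm(\mathbf u_\e)|\le Ce^{-aL}+C|u_\e(y,2\bar h-s)-u_\e(y,-s)|.
\]
As $\sup|\bar h|\to0$ and $\partial_su_\e$ is bounded in $L^2$ away from $\Gamma_t$, this error contributes $o(1)$.
\end{proof}

We can now derive an approximate weak form of \eqref{Kb} and \eqref{Kd}. Choose a smooth compactly supported matrix field $\mathbf P$ on $\R^{2N}$ whose restriction to $\PP$ is the tangent projection of $\PP^*$ times a cutoff. We take the cutoff compactly supported in $\PP^*$ and equal to one near the traces of $v$. Let $\boldsymbol\alpha(y,t)\in\R^{2N}$ be the value of $\dot{\mathbf v}$ on $\Gamma_t$, which is tangent to $\PP^*$. With $\chi_0$ as in Lemma~\ref{lem:data}, define
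\[
X[u]:=\Pi(u)\Big(\dot v+\chi_0(s)\big[(\mathbf P(\mathbf u)-\mathbf P(\mathbf v))\boldsymbol\alpha\big]_\pm\Big).
\]
Then $X[v]=\dot v$, and $X[u]$ is tangent to $M_\pm$ at $u$. By Lemma~\ref{lem:pair}, its traces form the pair $\mathbf P(\mathbf u)\boldsymbol\alpha$.

\begin{prop}\label{prop:weak}
Let $\mathcal G:=\langle\partial_tu,X[u]\rangle+\fa(u,X[u])$. Then $\big|\int_0^{t_1}\mathcal G\big|\le C\int_0^{t_1}D$ for all $t_1\in[0,T]$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Test \eqref{AC} with $(1-\chi)X[u_\e]$. By \eqref{Pi} the potential drops out, and
\[
\int_0^{t_1}\!\!\int(1-\chi)\big(\partial_tu_\e\cdot X[u_\e]+\partial_iu_\e\cdot\partial_iX[u_\e]\big)=\int_0^{t_1}\!\!\int\chi'\,\partial_su_\e\cdot X[u_\e].
\]
The map $X[u_\e]$ is a smooth function of $(x,t,\mathbf u_\e)$ on each side, and $u_\e$ converges boundedly almost everywhere. So every term passes to the limit except those quadratic in the gradient. These leave an error of at most $C\int_0^{t_1}D$. It remains to bound $\int_0^{t_1}\!\int\chi'\partial_su\cdot X[u]$ as $\delta\to0$.

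Let $Z^1,\dots,Z^{2N}$ be the extensions given by Lemma~\ref{lem:strat} of the columns of $\mathbf P|_\PP$. Apply Lemma~\ref{lem:flux} to $Z^l$ and $\alpha_l$, integrate in time, and use \eqref{apriori} and \eqref{mlim}. This gives
\[
\Big|\int_0^{t_1}\!\!\int_{\Gamma_t}\!\int\chi'\,\partial_su\cdot\sum_l\alpha_l\Pi(u)Z^l_\pm(\mathbf u)\,ds\,dy\,dt\Big|\le C\int_0^{t_1}D+o_\delta(1).
\]
Each $Z^l$ is Lipschitz and agrees on $\PP$ with the corresponding column of $\mathbf P$. By Lemma~\ref{lem:pair}, for $|s|<\delta$,
\[
\Big|X[u]-\sum_l\alpha_l\Pi(u)Z^l_\pm(\mathbf u)\Big|\le C\big(|s|+\dist(\mathbf u,\PP)\big)\le C\delta+C\int_{-\delta}^\delta|\partial_su|\,ds.
\]
Also $dx=(1+O(s))\,ds\,dy$. The two flux integrals therefore differ by at most $C\iint_{\{|s|<\delta\}}(1+|\nabla u|^2)=o_\delta(1)$.
\end{proof}

\subsection{Comparison with the classical solution}

We need one geometric fact. Let $p(t)$ be a smooth curve in a submanifold $S$, and let $\mathsf n(t)$ be a smooth normal field along it. For $p'\in S$ near $p$ and $X\in T_{p'}S$,
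\begin{equation}\label{quad}
|\mathsf n\cdot(p'-p)|+|\dot{\mathsf n}\cdot(p'-p)+\mathsf n\cdot X|\le C\big(|p'-p|^2+|X-\dot p|^2\big).
\end{equation}
To see this, let $\varpi$ be the tangential part of $p'-p$ at $p$, and let $\mathrm{II}$ be the second fundamental form. Up to the stated error, $p'-p=\varpi$ and $\mathsf n\cdot X=\mathsf n\cdot\mathrm{II}(\varpi,\dot p)$. On the other hand $\dot{\mathsf n}\cdot\varpi=-\mathsf n\cdot\mathrm{II}(\dot p,\varpi)$. For bounded $p'$ and $X$ with $p'$ far from $p$, the inequality \eqref{quad} is trivial, whether or not $p'$ lies in $S$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $w:=u-v$, $X:=X[u]$ and $\Xi:=X-\dot v$. Let $\|w\|_1^2:=\|w\|^2+\fa(w,w)$. Since $u$ is bounded and $v$ is smooth, $\|\Xi\|_1\le C\|w\|_1$. Set $\mathsf N:=\partial_tv-\Delta v$ and $\mathbf n:=(\partial_\nu v_-,-\partial_\nu v_+)$, which by \eqref{KRS} are normal to $M_\pm$ and to $\PP^*$. Integration by parts gives
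\[
r(\phi):=\fa(v,\phi)+\langle\partial_tv,\phi\rangle=\int\mathsf N\cdot\phi+\int_{\Gamma_t}\mathbf n\cdot\bphi.
\]
In particular $r(\dot v)=0$, so
\begin{equation}\label{Ev}
\frac{d}{dt}\frac12\fa(v,v)=-\langle\partial_tv,\dot v\rangle+\frac12\fb(v,v).
\end{equation}
Let $v^\sharp:=(\partial_t+B\cdot\nabla+\dv B)\partial_tv$. Differentiating the formula for $r$, with $\phi$ transported by $B$, we find
\begin{align*}
r'(\phi)&:=\fa(\dot v,\phi)+\fb(v,\phi)+\langle v^\sharp,\phi\rangle\\
&\phantom{:}=\int(\dot{\mathsf N}+\mathsf N\dv B)\cdot\phi+\int_{\Gamma_t}(\dot{\mathbf n}+\mathbf n\dv_{\Gamma_t}B)\cdot\bphi.
\end{align*}
Apply \eqref{quad} to $M_\pm$ and to $\PP^*$, using Lemma~\ref{lem:pair}. Together with the trace inequality this gives
\begin{equation}\label{rr}
|r(w)|\le\frac14\fa(w,w)+C\|w\|^2,\qquad|r'(w)+r(X)|\le C\|w\|_1^2.
\end{equation}

Consider the relative energy
\[
\mathcal E:=\frac12\fa(u,u)-\frac12\fa(v,v)+\langle\partial_tv,w\rangle=\frac12\fa(w,w)+r(w).
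\]
We have $\frac{d}{dt}\langle\partial_tv,w\rangle=\langle\partial_tv,\dot w\rangle+\langle v^\sharp,w\rangle$ and $w(0)=0$. So Lemma~\ref{lem:energy} and \eqref{Ev} yield $(\mathcal E+D)(t_1)\le\int_0^{t_1}(\mathcal S+CD)$ for almost every $t_1$, where
\begin{align*}
\mathcal S&=-\langle\partial_tw,\dot u\rangle+\frac12\fb(w,w)+\fb(v,w)+\langle v^\sharp,w\rangle\\
&=-\langle\partial_tw,\dot w\rangle+\frac12\fb(w,w)+r'(w)-\langle\partial_tw,\dot v\rangle-\fa(w,\dot v).
\end{align*}
Since $\mathcal G=\langle\partial_tw,X\rangle+\fa(w,X)+r(X)$, this becomes
\[
\mathcal S=-\langle\partial_tw,\dot w\rangle+\frac12\fb(w,w)+\langle\partial_tw,\Xi\rangle+\fa(w,\Xi)+r'(w)+r(X)-\mathcal G.
\]
By \eqref{rr} and $\dot w=\partial_tw+B\cdot\nabla w$, we get $\mathcal S\le-\frac12\|\partial_tw\|^2+C\|w\|_1^2-\mathcal G$.

Choose $K$ so large that $\mathcal E+K\|w\|^2\ge\frac14\|w\|_1^2$, and note that $\frac{d}{dt}K\|w\|^2\le\frac12\|\partial_tw\|^2+C\|w\|_1^2$. With Proposition~\ref{prop:weak} we conclude that, for almost every $t_1$,
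\[
\|w(t_1)\|_1^2+D(t_1)\le C\int_0^{t_1}\big(\|w\|_1^2+D\big)dt.
\]
Gronwall's inequality gives $u=v$ and $D=0$. The limit does not depend on the subsequence, so the whole family converges.

Now \eqref{EI} and \eqref{Ev} show that $u_\e$ is well prepared at every time $t$. By \eqref{dsmall}, $\mu_\e(t)$ and $e_\e(t)$ have the same weak limit off $\Gamma_t$. Lower semicontinuity then forces $\nabla u_\e(t)\to\nabla v(t)$ in $L^2_{loc}$ there.
\end{proof}

\section{Obstructions to convergence}

\subsection{A polynomial potential}

We now show that the exceptional set $\PP\setminus\PP^*$ cannot be dispensed with, even when $\PP$ is smooth. For $(\phi,\omega)\in\R\times\R^3$ let
\begin{equation}\label{Wpoly}
W(\phi,\omega):=\frac12(1-\phi^2)^2\big(1+P(\omega)\big)+(|\omega|^2-1)^2,\qquad P(\omega):=\omega_2^2\big(\omega_1^2+(\omega_1-\omega_2)^2\big).
\end{equation}

\begin{thm}\label{thm:poly}
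The potential \eqref{Wpoly} satisfies \emph{(A1)--(A4)} with $M_\pm=\{\pm1\}\times\mathbb S^2$. Its minimal connections are the translates of $(\tanh z,\omega)$, where $\omega$ is a constant on the equator $\mathbb S^2\cap\{\omega_2=0\}$. For every $n\ge2$ there are a classical solution $v$ of \eqref{KRS} on some interval $[0,T]$, and solutions $u_\e$ of \eqref{AC} well prepared for $v$ at $t=0$, such that
\[
\liminf_{\e\to0}\|u_\e(T)-v(T)\|_{L^2}>0.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We have $0\le P\le3|\omega|^4$ and
\[
(\phi,\omega)\cdot\nabla W\ge2\phi^2(\phi^2-1)(1+P)+4|\omega|^2(|\omega|^2-1),
\]
which gives (A1). Conditions (A2) and (A3) are clear. For any competitor, $H\ge\frac12\int\phi'^2+(1-\phi^2)^2\ge\frac43$. Equality holds exactly for the stated curves. Along them the Jacobi equation decouples. The $\omega$-part has a positive semidefinite coefficient matrix, so it has no nonzero solution vanishing at both ends. The $\phi$-part is scalar. This proves (A4).

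The essential property of $P$ is the identity
\[
\partial_1P-\partial_2P=-2\omega_2(2\omega_1-3\omega_2)(\omega_1-\omega_2).
\]
It shows that, for any solution of \eqref{AC}, the function $\omega_1-\omega_2$ solves a linear equation $(\partial_t-\Delta)(\omega_1-\omega_2)=c_\e(x,t)(\omega_1-\omega_2)$ with $c_\e$ bounded. By the maximum principle,
\begin{equation}\label{inv}
\omega_1\le\omega_2\text{ at }t=0\quad\Longrightarrow\quad\omega_1\le\omega_2\text{ for all }t\ge0.
\end{equation}

We construct a classical solution that violates \eqref{inv}. For small $\beta\ge0$, let $\tilde\omega(x_n,t)$ be the harmonic map flow from $\R/2\pi\mathbb Z$ into $\mathbb S^2$ with initial values
\[
\tilde\omega_1=\tfrac12(\sin^2x_n-\beta),\qquad\tilde\omega_2=\tfrac12\sin x_n,\qquad\tilde\omega_3>0.
\]
It is smooth for a short time. By uniqueness, $\tilde\omega_1$ and $\tilde\omega_3$ are even and $\tilde\omega_2$ is odd, about both $0$ and $\pi$. Take $\Gamma_t=\{x_n=0\}\cup\{x_n=\pi\}$, and set
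\[
v_\pm:=\big(\pm1,\tilde\omega(|x_n|,t)\big)\quad\text{for }0<\pm x_n<\pi.
\]
On $\Gamma_t$ the two $\omega$-traces agree and lie on the equator. Both normal derivatives point in the $\omega_2$ direction, so \eqref{Kd} holds. Thus $v$ is a classical solution.

The data of Lemma~\ref{lem:data} have the same $\omega$-component as $v(0)$, so they satisfy $\omega_1\le\omega_2$. For $\beta=0$ we have $\tilde\omega_1(0,0)=0$ and $\partial_t\tilde\omega_1(0,0)=1$. Hence $\tilde\omega_1(0,T)>0=\tilde\omega_2(0,T)$ for small $T>0$. By continuous dependence, this persists for small $\beta>0$. So $v(T)$ satisfies $\omega_1>\omega_2$ on an open set, and \eqref{inv} completes the proof.
\end{proof}

In this example $\PP\setminus\PP^*$ is a nowhere dense subanalytic subset of a circle, so it is finite. For all but finitely many small $\beta>0$, Theorem~\ref{thm:main} gives convergence on an initial time interval, and convergence is lost afterwards.

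The mechanism does not depend on the flat interface. The bound \eqref{apriori} and Lemma~\ref{lem:pair} use only (A1)--(A3) and the initial data. So for any smooth mean curvature flow and any well-prepared data with $\omega_1\le\omega_2$, every limit satisfies $\omega_2=0$ and $\omega_1\le0$ on $\Gamma_t$. This one-sided constraint cannot be detected from the wells or from the minimal connections.

\subsection{Smooth potentials}

Without analyticity such barriers can be dense. The effect resembles pinning by a wiggly energy \cite{ACJ}, although here $W$ does not depend on $\e$.

\begin{thm}\label{thm:smooth}
There is a $C^\infty$ potential on $\R^4$ satisfying \emph{(A1)--(A4)}, for which $\PP$ is a smooth closed curve containing an open arc with the following property. Every open subarc contains the traces of a classical solution $v$ such that some solutions $u_\e$, well prepared for $v$ at $t=0$, satisfy $\liminf_{\e\to0}\|u_\e(t)-v(t)\|_{L^2}>0$ for every $t>0$.
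\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Take a smooth $\rho\ge0$ supported in $(\frac12,2)$ with $\sum_{k\in\mathbb Z}\rho(2^kr)=1$ for $r>0$. For a large $k_0$ define
\[
\varsigma(\theta,r):=\sum_{k\ge k_0}\rho(2^kr)\,4^{-k}\sin(4^k\theta),\qquad P(\omega):=F\Big(\omega_2+\frac12\varsigma(\omega_1-\omega_2,\omega_2)\Big),
\]
where $F(r)=e^{-1/r^2}$ and $F(0)=0$. We have $|\varsigma|\le4r^2$, $|\varsigma_\theta|\le1$ and $|\varsigma_r|\le C2^{-k_0}$, and $\varsigma=0$ unless $0<r<2^{1-k_0}$. All derivatives of $\varsigma$ are bounded by powers of $1/r$. Hence $P$ is smooth, it is bounded together with its gradient, and it vanishes exactly on $\{\omega_2=0\}$. Moreover,
\[
\partial_1P=\tfrac12F'\varsigma_\theta,\qquad\partial_2P=F'\big(1-\tfrac12\varsigma_\theta+\tfrac12\varsigma_r\big),
\]
so $\partial_2P\ge0$ for $\omega_2\ge0$. If $j\ge k_0$, $\theta\in2\pi4^{-j}\mathbb Z$ and $0<r\le2^{-j-1}$, then $\varsigma_\theta=1$ and $\varsigma_r=0$. Thus $\partial_1P=\partial_2P$ on the corresponding segments $\omega_1-\omega_2=\theta$, $0\le\omega_2\le2^{-j-1}$.

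Let $S\subset\R^3$ be the boundary of a smooth convex body, containing $[-2,2]^2\times\{0\}$. Let $W_S\ge0$ be smooth and vanish exactly on $S$, with nondegenerate normal Hessian. We take $W_S=\omega_3^2$ near $[-1,1]^2\times\{0\}$, and $W_S=|\omega|^2$ for large $|\omega|$. With a nonzero $b\in C_c^\infty((-1,1))$, $b\ge0$, put
\[
W(\phi,\omega):=\frac12(1-\phi^2)^2+b(\phi)P(\omega)+W_S(\omega).
\]
As before, (A1)--(A4) hold with $M_\pm=\{\pm1\}\times S$. The minimal connections are the translates of $(\tanh z,\omega)$, with $\omega$ a constant on the smooth curve $S\cap\{\omega_2=0\}$.

Given an open interval in $(-\frac12,\frac12)$, choose $j$ large and $\theta\in2\pi4^{-j}\mathbb Z$ so that the interval contains $[\theta,\theta+4^{-j}]$. Consider the parallelogram
\[
K:=\{\omega_3=0,\ \ 0\le\omega_2\le2^{-j-1},\ \ \theta-2\pi4^{-j}\le\omega_1-\omega_2\le\theta\}.
\]
On $K$ the field $-\nabla_\omega W$ lies in the plane of $K$, and along each side it is tangent or points inward. A closed convex set with this property is invariant under the parabolic system \cite{We}. So solutions of \eqref{AC} that start in $\R\times K$ remain there.

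With the same interface as before, let $v_\pm=(\pm1,\omega)$, where
\[
\omega_1=\theta+4^{-j}(1-e^{-4t}\cos2x_n),\qquad\omega_2=2\cdot4^{-j}e^{-t}|\sin x_n|,\qquad\omega_3=0.
\]
This is a classical solution, and its trace has $\omega_1$ in the given interval. At $t=0$ it takes values in $\R\times K$, and so do the data of Lemma~\ref{lem:data}. For every $t>0$ it satisfies $\omega_1-\omega_2>\theta$ near the interface.
\end{proof}

We close with the limits of these results. The examples contradict the system \eqref{KRS} through its transmission law; they are not counterexamples to \eqref{Ka} or \eqref{Kb}. We have not identified the law that replaces \eqref{Kd} at an exceptional pair. Nor do we know whether (A4) can be removed from Theorem~\ref{thm:main} when both wells have codimension at least two. It is used only to make the end point map $\p(q)$ an embedding.

\end{document}
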